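\documentclass{amsproc}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\lra}{\longrightarrow}
\newcommand{\smin}{\smallsetminus}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\sK}{\mathcal K}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator{\hofiber}{hofiber}
\DeclareMathOperator{\emb}{emb}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\intr}{int}

\begin{document}

\title{Occupants of codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
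Manifold calculus describes a smooth manifold through its finite subsets, and in general it fails to converge for diffeomorphism groups. We show that submanifolds of handle codimension two, used in place of finite subsets, recover the diffeomorphism type and the diffeomorphism group of every closed connected manifold (orientable if the dimension is four). They also recover the boundary of any compact manifold, and many spaces of codimension zero embeddings.
\end{abstract}
\maketitle

\section{Thin occupants}
\subsection{Formulation of the problem}
Tillmann and Weiss \cite{TW} describe the complement of a submanifold, and the boundary of a compact manifold, in terms of the complements of finite sets of \emph{occupants}; see also \cite{T}. Embedding calculus \cite{W,GW,GK} describes spaces of embeddings in terms of finite sets. Both descriptions assume codimension at least three. We ask how much larger the occupants have to be if that assumption is dropped.

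Manifolds are smooth, of dimension $d$ unless otherwise stated, and corners are rounded. Fix a closed $(d-1)$-manifold $Z$, possibly empty. A \emph{$Z$-manifold} $M$ has $Z$ as a union of boundary components. The rest of its boundary is the \emph{free boundary} $\partial_1M$, and $M^\circ=M\smin\partial_1M$. Let $\emb(M,N)$ be the space of embeddings which are the identity on $Z$, with the weak $C^\infty$ topology. Its weak homotopy type does not change if we delete free boundaries. If $M$ is compact and connected and $\partial M=Z$, then $\emb(M,M)=\Diff_\partial(M)$.

Call a compact $Z$-manifold \emph{thin} if it can be built from a collar on $Z$ by attaching handles of index $\le d-2$. Let $\sK(M)$ be the discrete poset of thin codimension zero submanifolds of $M^\circ$. Restriction gives a map
\begin{equation}\label{eqn-emb}
\emb(M,N)\lra T(M,N):=\holim_{K\in\sK(M)}\emb(K,N).
\end{equation}
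If $M$ is a compact $Z$-submanifold of $N$, inclusion gives a map
\begin{equation}\label{eqn-comp}
N\smin M\lra \holim_{K\in\sK(M)}\,N\smin K.
\end{equation}
The question is whether these are weak equivalences.

\begin{thm}\label{thm-emb}
Let $d\ge3$ and $\partial M=Z=\partial N$. The map \eqref{eqn-emb} is a weak equivalence in each of the following cases:
\begin{itemize}
\item[(a)] $d=3$;
\item[(b)] $d\ge5$ and $M$ is compact and connected;
\item[(c)] $d\ge5$ and every component of $N$ has a spin universal cover;
\item[(d)] $M$ is connected and orientable and has exactly one end.
\end{itemize}
\end{thm}

Let $h_M$ be the presheaf $\emb(-,M)$ on the topologically enriched category of thin $Z$-manifolds and embeddings. By lemma~\ref{lem-presheaf}, $T(M,N)$ is the derived mapping space $\map(h_M,h_N)$. So for $d\ne4$ the functor $M\mapsto h_M$ is fully faithful on closed connected manifolds, and also on all spin manifolds. Dimension four is allowed in case (d), and there is the following addition.

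\begin{thm}\label{thm-four}
Let $d=4$ and let $M,N$ be compact and connected, with $\partial M=Z=\partial N$. Then \eqref{eqn-emb} is a weak equivalence onto a union of path components. If $M$ and $N$ are orientable, this union is the space of all equivalences $h_M\to h_N$.
\end{thm}

In particular two closed connected orientable $4$-manifolds are diffeomorphic as soon as their presheaves of $2$-handlebodies are equivalent.

\begin{thm}\label{thm-comp}
Let $d\ge2$ and $\partial N=Z$. The map \eqref{eqn-comp} is always a weak equivalence. In particular, taking $Z=\emptyset$ and adding an outer collar to $M$, we have
\[ \partial M\simeq\holim_{K\in\sK(M)}\,M\smin K \]
for every compact manifold $M$ of dimension $\ge2$.
\end{thm}

The closest earlier result is the theorem of Krannich and Kupers \cite{KK1} that embedding calculus converges for compact surfaces. A thin surface is a union of discs and a collar, so their theorem is the two-dimensional counterpart of theorem~\ref{thm-emb}. The most direct extension of it to higher dimensions is false, and this shows that the index $d-2$ cannot be lowered. Namely, if only handles of index $\le d-3$ are allowed, then the target of \eqref{eqn-emb} becomes the usual $T_\infty\emb(M,N)$, by \cite{GW,GK} and transitivity of Kan extensions. That limit does not recover $\Diff_\partial(D^3)$, nor $\Diff_\partial(M)$ for any compact connected spin $M$ of dimension $\ge5$ \cite{KK2}. It does not distinguish smooth structures on closed simply connected $4$-manifolds \cite{KnK}.

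The proofs go by puncturing the handles of index $d$ and $d-1$, a standard device in manifold calculus. The new step is to fill in the punctures of a $(d-1)$-handle, where the usual disjunction estimates get worse as the number of punctures grows. We show instead that the maps in a tower of error terms are nullhomotopic. This is done in section~\ref{sec-fill}. Theorem~\ref{thm-comp} is proved in section~\ref{sec-places}, and the other two in section~\ref{sec-solid}.

We use the parametrized isotopy extension theorem \cite{P} freely. We do not distinguish between boundary conditions imposed pointwise, on jets or on germs.

\subsection{Presheaves and punctures}
For an enriched presheaf $G$ on thin $Z$-manifolds put $TG(M)=\holim_{K\in\sK(M)}G(K)$. We need the following form of the Seifert--van Kampen theorem \cite[A.3.1]{L}. Let $c\mapsto O_c$ be a functor from a poset to the open subsets of a space $X$. If for each $x\in X$ the subposet of all $c$ with $x\in O_c$ is weakly contractible, then $\hocolim_cO_c\to X$ is a weak equivalence.

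\begin{lem}\label{lem-presheaf}
There is a weak equivalence $\map(h_M,G)\simeq TG(M)$, natural in $G$ and for inclusions of $M$. If $M$ is thin, then $G(M)\simeq TG(M)$.
\end{lem}

\begin{proof}
Let $J$ be thin. For $e\in\emb(J,M^\circ)$, the poset of all $K\in\sK(M)$ with $e(J)\subset K^\circ$ is nonempty and downward directed, because we can enlarge $e(J)$ by an arbitrarily small collar. Applying the theorem just quoted to the open sets $\emb(J,K^\circ)$ gives $\hocolim_Kh_K\simeq h_M$. Now use the Yoneda lemma.
\end{proof}

By a \emph{diagram} we mean a covariant functor $X$ from finite subsets of $\{1,2,\dots\}$ to spaces. Write $[m]=\{1,\dots,m\}$ and
\[ \Lambda_mX=\holim_{\emptyset\ne S\subset[m]}X(S),\qquad
\Lambda X=\holim_{S\ne\emptyset}X(S)\simeq\holim_m\Lambda_mX. \]
Call $X$ a \emph{limit diagram} if $X(\emptyset)\to\Lambda X$ is a weak equivalence. Constant diagrams are limit diagrams, and so are homotopy limits of limit diagrams. Suppose that $X\to Y$ is a map to a limit diagram, and that its homotopy fiber over each point of $Y(\emptyset)$ is a limit diagram. Then $X$ is a limit diagram.

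Let $M=M'\cup H$ be compact, where $H=D^j\times D^{d-j}$ is a handle of index $j\in\{d-1,d\}$ attached along $\partial_0H=S^{j-1}\times D^{d-j}$. Choose disjoint closed $j$-discs $B_1,B_2,\dots$ in $\frac12D^j$. The \emph{tubes} are $U_s=B_s\times D^{d-j}$; they are balls if $j=d$. Put
\[ H_S=H\smin\bigcup_{s\in S}\big(\intr(B_s)\times D^{d-j}\big),\qquad M_S=M'\cup H_S. \]
For $S\ne\emptyset$, the manifold $M_S$ is obtained from $M'$, up to a collar, by attaching $|S|-1$ handles of index $j-1$.

\begin{lem}\label{lem-descent}
For $d\ge 2$ and every $G$, the diagram $S\mapsto TG(M_S)$ is a limit diagram.
\end{lem}

\begin{proof}
Let $a_s$ be the product of the center of $B_s$ with $D^{d-j}$, and let $a_S=\bigcup_{s\in S}a_s$. The inclusion $M_S\to M\smin a_S$ is an isotopy equivalence. By lemma~\ref{lem-presheaf} it suffices to show that
\[ \hocolim_{S\ne\emptyset}\,\emb(J,M^\circ\smin a_S)\lra\emb(J,M^\circ) \]
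is a weak equivalence for thin $J$.

Choose a Morse function on the bordism $J$ with critical points of index $\le d-2$. Let $\varphi_t\colon J\to J$, for $t\ge0$, be a downward gradient-like flow, slowed so that it is stationary on $Z$. The compact set $\Sigma=\bigcap_t\varphi_t(J)$ is the union of $Z$ and the descending manifolds. Let $O_S$ be the open set of all $e\in\emb(J,M^\circ)$ with $e(\Sigma)\cap a_S=\emptyset$. The deformation $e\mapsto e\varphi_t$ shows that $\emb(J,M^\circ\smin a_S)\to O_S$ is a weak equivalence. Hence the homotopy colimit is weakly equivalent to the open set $O=\bigcup_sO_{\{s\}}$.

Let $(e_x)_{x\in D^k}$ be a smooth family of embeddings, with $e_x\in O$ for $x\in\partial D^k$. Consider the tuples $(x,y_1,\dots,y_{k+1})$ with $y_s\in\Sigma$ and $e_x(y_s)\in \intr(B_s)\times D^{d-j}$ for all $s$. They form a countable union of manifolds of dimension at most
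\[ k+(k+1)(d-2)<(k+1)j, \]
mapping smoothly to $B_1\times\dots\times B_{k+1}$. So there are points outside the image arbitrarily near the tuple of centers. A small ambient isotopy taking such a point to the tuple of centers moves the family into $O$, and keeps its boundary in $O$. Therefore $O\to\emb(J,M^\circ)$ is a weak equivalence.
\end{proof}

\begin{cor}\label{cor-induction}
Let $G\to\emb(-,N)$ be an objectwise fibration of enriched presheaves on compact $Z$-manifolds. For compact $M\subset N$ let $F(M)$ be the fiber over the inclusion. If $S\mapsto F(M_S)$ is a limit diagram for all $M$ and $H$ as above, then $F(M)\simeq\holim_{K\in\sK(M)}F(K)$ for all compact $M\subset N$.
\end{cor}

\begin{proof}
The homotopy limit is the homotopy fiber of $TG(M)\to T(M,N)$. So the claim holds for thin $M$, and by lemma~\ref{lem-descent} it holds for $M$ if it holds for all $M_S$ with $S\neq\emptyset$. Take $H$ of maximal index, and use lexicographic induction on the numbers of $d$-handles and $(d-1)$-handles.
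\end{proof}

\section{Unoccupied places}\label{sec-places}
\subsection{Tame diagrams}
A sequential colimit of limit diagrams need not be a limit diagram. Such colimits will occur later, so we use a stronger condition. For a functor $A$ from finite subsets of $\{1,2,\dots\}$ to abelian groups, let $C_m(A)$ be the total cochain complex of its restriction to subsets of $[m]$, with $A(S)$ in degree $|S|$.

\begin{defn}\label{defn-tame}
A diagram $X$ is \emph{tame} if
\begin{itemize}
\item[(1)] for $m\ge3$, the fundamental groupoids of the $X(S)$, for $S\subset[m]$, form a homotopy cartesian cube;
\item[(2)] for $x\in X(\emptyset)$, $t\ge2$, $m\ge1$ and $A=\pi_t(X(-),x)$, the projection $C_{m+1}(A)\to C_m(A)$ is zero on cohomology.
\end{itemize}
\end{defn}

\begin{lem}\label{lem-tame}
Tame diagrams are limit diagrams. A sequential homotopy colimit of tame diagrams is tame.
\end{lem}

\begin{proof}
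By (1), the Postnikov $1$-truncation of $X$ is a limit diagram. By (2), the tower of complexes $C_m(A)$ has vanishing homotopy limit, so that $S\mapsto K(A(S),t)$ is a limit diagram. By induction all Postnikov truncations of $X$ are limit diagrams, and so is their homotopy limit $X$. For the second statement, filtered colimits commute with homotopy groups, with finite homotopy limits of groupoids and with cohomology of complexes.
\end{proof}

\subsection{The edge lemma}
Let $Y$ be a space of CW type with two points $a,b$. Let $Y^S$ be obtained by attaching an edge from $a$ to $b$ for each $s\in S$.

\begin{lem}\label{lem-edge}
The diagram $S\mapsto Y^S$ is tame.
\end{lem}

\begin{proof}
For (1), let $\Pi^S$ be the fundamental groupoid of $Y^S$ on the object set $Y$. It is obtained from $\Pi^\emptyset$ by freely adjoining isomorphisms $t_s\colon a\to b$ for $s\in S$. Uniqueness of reduced words gives $\Pi^R\cap\Pi^S=\Pi^{R\cap S}$. An object of the homotopy limit over nonempty $S\subset[m]$ consists of objects $x_1,\dots,x_m$ and morphisms $g_{ij}\colon x_j\to x_i$ in $\Pi^{\{i,j\}}$ with $g_{ij}g_{jk}=g_{ik}$. A morphism is a compatible family of morphisms $f_i$ in $\Pi^{\{i\}}$. The functor from $\Pi^\emptyset$ is fully faithful because $\Pi^{\{1\}}\cap\Pi^{\{2\}}=\Pi^\emptyset$.

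Given an object, cancel as many letters $t_s^{\pm1}$ as possible in $g_{12}g_{23}$. This gives
\[ g_{12}=uv,\qquad g_{23}=v^{-1}w,\qquad g_{13}=uw, \]
where no such letters cancel in the three products. Each letter $t_s^{\pm1}$ of $u$ occurs in both $g_{12}$ and $g_{13}$, so $u\in\Pi^{\{1\}}$. Likewise $v\in\Pi^{\{2\}}$ and $w\in\Pi^{\{3\}}$. After an isomorphism we can therefore assume $g_{12}=g_{23}=g_{13}=1$. For $k>3$ we then have $g_{1k}=g_{2k}\in\Pi^{\{k\}}$, and another isomorphism makes all $g_{ij}$ identities.

For (2), let $S\subset[m]$. The space $Y^{S\cup\{m+1\}}$ has an infinite cyclic cover made of copies $Y^S\times\{n\}$ and edges from $(a,n)$ to $(b,n+1)$. Retract it to $Y^S\times\{0\}$ by collapsing everything on the positive side to $(a,0)$ and everything on the negative side to $(b,0)$. For $t\ge2$ this gives a left inverse of $A(S)\to A(S\cup\{m+1\})$, natural in $S$. So $C_m(A)\to C_m(A(-\cup\{m+1\}))$ is injective on cohomology. Its homotopy fiber is $C_{m+1}(A)$, and (2) follows.
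\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-comp}]
Apply corollary~\ref{cor-induction} to
\begin{equation}\label{eqn-G}
G(K)=\{(e,y)\mid e\in\emb(K,N),\ y\in N\smin e(K)\}.
\end{equation}
We must check that $S\mapsto N\smin M_S$ is a limit diagram. If $j=d$, then $N\smin M_S$ is the disjoint union of $N\smin M$ and open balls indexed by $S$. A point of the homotopy limit cannot use the balls, as we see by comparing its values at $\{s\}$, $\{s'\}$ and $\{s,s'\}$. If $j=d-1$, take the closure of $N\smin M_S$, collapse the two faces $D^{d-1}\times\{\pm1\}$ of $H$ to points and collapse each tube to an edge. This gives a natural equivalence with a diagram as in lemma~\ref{lem-edge}.
\end{proof}

\begin{rem}
The cancellation argument is of the kind used by Kan \cite{Kan} to classify comultiplications on groups. For $d=2$, theorem~\ref{thm-comp} is a statement about thickened finite sets, as in \cite{TW}.
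\end{rem}

\section{Filling in punctures}\label{sec-fill}
\subsection{Formulation of the problem}
From now on $d\ge3$. The \emph{exterior} of a codimension zero embedding of a compact manifold is the closure of the complement of its image. Let $V$ be a manifold, possibly noncompact, with an embedding $\partial_0H\to\partial V$. Let $E_S(V)$ be the space of embeddings $H_S\to V$ which extend it and otherwise avoid $\partial V$. We want to know when $S\mapsto E_S(V)$ is a limit diagram. Only one component of $V$ matters, so we assume that $V$ is connected.

\begin{defn}
A manifold is \emph{admissible} if the universal cover of each component with nonempty boundary has the following property: for $d\ge5$, it is spin; for $d\le4$, all its compact codimension zero submanifolds embed in $\RR^d$.
\end{defn}

\begin{prop}\label{prop-fill}
The diagram $S\mapsto E_S(V)$ is a limit diagram in these cases:
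\begin{itemize}
\item[(i)] $j=d$;
\item[(ii)] $j=d-1$ and $V$ is admissible;
\item[(iii)] $j=d-1$ and $V$ is the relevant component of the exterior of an embedding $M'\to N$, where $M=M'\cup H$ is orientable and $\partial_1M$ is connected.
\end{itemize}
\end{prop}

The proof takes the rest of this section. We start with a remark which is used several times. Suppose that $Q$ is compact and connected, embeds in $\RR^d$, and is glued to a manifold $W$ along a $(d-1)$-disc in both boundaries. An outer collar on that disc is a ball in $S^d$, whose exterior is a ball containing $Q$. So $W\cup Q$ embeds in $W\cup(\text{ball})$. Hence there is an embedding $W\cup Q\to W$ whose restriction to $W$ is isotopic to the identity, by an isotopy supported near the disc. We say that $Q$ can be \emph{absorbed}.

\begin{lem}\label{lem-adm}
If $W'$ is obtained from $W$ by attaching a $1$-handle, then $W'$ is admissible if and only if $W$ is. All $3$-manifolds are admissible.
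\end{lem}

\begin{proof}
The universal covers for $W'$ are made from those for $W$ by joining them with $1$-handles in the pattern of a tree. This proves the first statement, using absorption if $d\le4$.

A compact connected submanifold of the universal cover of a $3$-manifold $W$ embeds in the universal cover of a sufficiently large compact $W_0\subset W$. Since $W_0$ is a retract of its double, that cover embeds in the universal cover of a closed $3$-manifold. By prime decomposition and Perelman's geometrization theorem, the latter is a connected sum, in the pattern of a tree, of copies of $S^3$, $\RR^3$ and $S^2\times\RR$. Its compact submanifolds embed in $S^3$, and the connected ones with nonempty boundary embed in $\RR^3$.
\end{proof}

\subsection{The spare tube}
Fix $\xi\in\Lambda E(V)$. Let $\Phi_m(V)$ and $\Phi(V)$ be the homotopy fibers of $E_\emptyset(V)\to\Lambda_mE(V)$ and $E_\emptyset(V)\to\Lambda E(V)$ over the points determined by $\xi$. We use the same notation for enlargements of $V$. Then $\Phi(V)\simeq\holim_m\Phi_m(V)$, and we must show that this is weakly contractible.

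Let $m\ge1$ and let $q\in E_{[m]}(V)$ be the value of $\xi$ at $[m]$. Let $W$ be the exterior of $q$, and let $W^+=W\cup q(U_{m+1})$ be the exterior of $q|H_{[m+1]}$. For $R\subset[m]$ write $\emb(U_R,W)$ for the space of embeddings of $\coprod_{s\in R}U_s$ which agree with $q$ on the \emph{sides} $\partial B_s\times D^{d-j}$. This is the fiber of $E_{[m]\smin R}(V)\to E_{[m]}(V)$ over $q$. Thus $\xi$ determines a point $\zeta$ of $\holim_{R\subsetneq[m]}\emb(U_R,W)$. If $Y\supset W$ is a manifold which still has those $m$ sides in its boundary, put
\[ \Phi[Y]=\hofiber_\zeta\Big(\emb(U_{[m]},Y)\lra\holim_{R\subsetneq[m]}\emb(U_R,Y)\Big). \]
Then $\Phi_m(V)\simeq\Phi[W]$. The space $\Lambda_{m+1}E(V)$ is the homotopy pullback of
\[ \Lambda_mE(V)\lra\holim_{\emptyset\ne S\subset[m]}E_{S\cup\{m+1\}}(V)\longleftarrow E_{\{m+1\}}(V). \]
The relevant homotopy fiber of the right-hand arrow is $\Phi[W^+]$. So $\xi$ determines a point $y\in\Phi[W^+]$, and there is a homotopy fiber sequence over $y$,
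\begin{equation}\label{eqn-fiber}
\Phi_{m+1}(V)\lra\Phi[W]\lra\Phi[W^+].
\end{equation}

If $j=d$, then $W^+$ is the disjoint union of $W$ and a ball, which the other balls cannot enter. So $\Phi[W]=\Phi[W^+]$ and $\Phi_{m+1}(V)$ is contractible. This proves case (i). Assume now that $j=d-1$. Then $W$ is connected, and $W^+$ is obtained from it by attaching a $1$-handle, the spare tube, along two discs which we call its \emph{feet}.

\begin{defn}\label{defn-star}
In case (iii), and in case (ii) for $d\le4$, let $V^*=V$. In case (ii) for $d\ge5$, choose two disjoint coordinate discs in $\partial V\smin\partial_0H$, one next to each end of $\partial_0H$. List the countably many diffeomorphism classes of compact connected spin manifolds $Q$ with a parametrized $(d-1)$-disc in $\partial Q$. In each coordinate disc attach one copy of every $Q$, using disjoint small round discs which converge to a point, and delete that point. Call the result $V^*$.
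\end{defn}

Deleting the two boundary points has no effect on $E_S(V)$. If $V$ is admissible, so is $V^*$. We call a map \emph{weakly null} if it becomes nullhomotopic on precomposition with any map from a finite complex.

\begin{lem}\label{lem-spare}
In cases \emph{(ii)} and \emph{(iii)}, for every $m\ge1$, the space $\Phi_m(V^*)$ is nonempty and the map $\Phi_{m+1}(V)\to\Phi_m(V^*)$ is weakly null.
\end{lem}

\begin{proof}
Let $W^*$ be the exterior of $q$ in $V^*$, so that $\Phi_m(V^*)\simeq\Phi[W^*]$. Say that $Y\supset W$ \emph{fits} if there is an embedding $Y\to W^*$ whose restriction to $W$ is isotopic to the inclusion, relative to the $m$ sides. In that case $\Phi[W]\to\Phi[W^*]$ factors through $\Phi[Y]$ up to homotopy.

In case (iii), the two feet can be joined by an arc in $\partial_1M$ which misses the ends of the first $m$ tubes. A small half ball in $W$ around the arc and the feet forms, together with the spare tube, a disc bundle over a circle. This lies in a collared neighborhood of the image of $M_{[m]}$, so it is orientable. It is therefore $S^1\times D^{d-1}$ and can be absorbed. So $W^+$ fits, and the claim follows from \eqref{eqn-fiber}.

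In case (ii), let $\widehat W\to W^+$ be the covering which corresponds to the subgroup $\pi_1W$ of $\pi_1W^+=\pi_1W*\ZZ$. It has the form
\[ \widehat W=A_-\cup W\cup A_+, \]
where $A_\pm$ meets $W$ in one foot, and consists of copies of the spare tube and of the universal cover of $W$ glued in the pattern of a tree. Each $U_s$ is simply connected and its side is connected. Hence an element of $\emb(U_R,W^+)$ has a unique lift to $\widehat W$ which takes the sides to their given positions in $W\subset\widehat W$. The lift is an embedding. Lifting is continuous, commutes with restriction in $R$, and leaves embeddings into $W$ unchanged. So the inclusion of $\Phi[W]$ in $\Phi[\widehat W]$ factors as
\[ \Phi[W]\lra\Phi[W^+]\lra\Phi[\widehat W]. \]
By \eqref{eqn-fiber}, the space $\Phi[\widehat W]$ is nonempty and $\Phi_{m+1}(V)\to\Phi[\widehat W]$ is nullhomotopic.

Any compact family in $\Phi[\widehat W]$ lies in $\Phi[Q_-\cup W\cup Q_+]$ for some compact connected $Q_\pm\subset A_\pm$ containing the feet. It remains to show that $Q_-\cup W\cup Q_+$ fits. The embedding $q$ is isotopic to the restriction of an element of $E_{\{1\}}(V)$, and $H_{\{1\}}$ is a collar on $\partial_0H$. So $W$ is diffeomorphic to $V$ with $m-1$ handles of index one attached, and is admissible. If $d\le4$, it follows that $Q_\pm$ embed in $\RR^d$ and can be absorbed. If $d\ge5$, they are spin. Slide each foot across its face of $H$, avoiding the first $m$ tubes, into the adjacent coordinate disc, and then to the place where a copy of $Q_\pm$ is attached in $V^*$. The resulting diffeomorphism of $W$ extends to the required embedding.
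\end{proof}

If $V^*=V$, the lemma shows that $\holim_m\Phi_m(V)$ is weakly contractible. What is left is case (ii) for $d\ge5$, where we have to compare $V$ with $V^*$.

\subsection{Handles of index at least three}
Assume $d\ge5$ and $j=d-1$. We use the following case of the Goodwillie--Klein theorem \cite[Thm.~C]{GK}. Let $L$ be a compact $d$-manifold, with a part $\partial_0L$ of its boundary embedded in $\partial Y$. Let $C_1,\dots,C_r\subset L$ be disjoint, each a disjoint union of thickened cocores of $p$-handles, where $r\ge2$. Put $C_R=\bigcup_{a\in R}C_a$. Then the cube of embedding spaces relative to $\partial_0L$,
\begin{equation}\label{eqn-GK}
R\mapsto\emb(L\smin C_R,Y)\qquad(R\subset[r]),
\end{equation}
is $(3-d+r(d-p-2))$-cartesian. It is important here that the estimate does not depend on the number of handles.

\begin{lem}\label{lem-conf}
For $e\in E_\emptyset(V)$ let $Y^S=\intr(V)\smin e(H_S)$. For each $k$, the diagram of ordered configuration spaces $S\mapsto\Conf_k(Y^S)$ is tame.
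\end{lem}

\begin{proof}
As in the proof of theorem~\ref{thm-comp}, the diagram $Y^S$ is equivalent to one of the kind in lemma~\ref{lem-edge}. This remains true after deleting finitely many points of $Y^\emptyset$. By general position $\Conf_k(Y^S)\to(Y^S)^k$ is an equivalence on fundamental groupoids. This gives condition (1).

Fix $z=(z_1,\dots,z_k)\in\Conf_k(Y^\emptyset)$. Since $V$ is connected, there is a smooth ray in $Y^\emptyset$ which starts at $z_k$, misses the other $z_i$, and ends on a face of $e(H)$ outside $\frac12D^{d-1}$. Deleting the ray from $Y^S$ does not change the homotopy type of $\Conf_{k-1}(Y^S)$. Adding the point $z_k$ therefore splits the forgetful fibration $\Conf_k(Y^S)\to\Conf_{k-1}(Y^S)$ on homotopy groups, naturally in $S$. By induction, for $t\ge2$,
\[ \pi_t(\Conf_k(Y^S),z)\cong\bigoplus_{i=1}^k\pi_t(Y^S\smin\{z_1,\dots,z_{i-1}\},z_i), \]
naturally in $S$. Now lemma~\ref{lem-edge} gives condition (2).
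\end{proof}

\begin{lem}\label{lem-handles}
Let $V'$ be obtained from $V$ by attaching a locally finite family of disjoint handles of index $\ge3$, away from $\partial_0H$. Then $\Phi(V)\to\Phi(V')$ is a weak equivalence.
\end{lem}

\begin{proof}
We need the square formed by $E_\emptyset(V)\to\Lambda E(V)$ and $E_\emptyset(V')\to\Lambda E(V')$ to be homotopy cartesian. Taking fibers in the other direction, it is enough to show that for each $e\in E_\emptyset(V')$,
\begin{equation}\label{eqn-vertical}
S\mapsto\hofiber_e\big(E_S(V)\to E_S(V')\big)
\end{equation}
is a limit diagram.

Let $V_n$ be the union of $V$ and the first $n$ handles, where $n$ is always so large that $e\in E_\emptyset(V_n)$. Then $E_S(V')\simeq\hocolim_nE_S(V_n)$. Let $L^i$ be a thickened cocore of the $i$-th handle and let $L_n=L^1\sqcup\dots\sqcup L^n$. It has handle dimension $\le d-3$ relative to its intersection with $\partial V_n$, and embeddings of $L_n$ will be fixed there. The inclusion $V\to V_n\smin L_n$ is an isotopy equivalence. Put $Y_n^S=V_n\smin e(H_S)$.

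Consider the homotopy fiber of
\[ \emb(H_S\sqcup L_n,V_n)\lra E_S(V_n)\times\emb(L_n,V_n) \]
over $e$ and the inclusion. Requiring the path to be constant in one factor or the other defines two subspaces,
\[ \hofiber\big(E_S(V_n\smin L_n)\to E_S(V_n)\big),\quad
\hofiber\big(\emb(L_n,Y_n^S)\to\emb(L_n,V_n)\big). \]
Both inclusions are weak equivalences by isotopy extension. They are natural in $S$, and also in $n$ if we extend embeddings by the inclusion of $L^{n+1}$. Since $\emb(L_n,V_n)$ does not depend on $S$, the claim about \eqref{eqn-vertical} will follow if
\[ X(S)=\hocolim_n\,\emb(L_n,Y_n^S) \]
is a limit diagram. We prove this more generally with each $L^i$ replaced by a compact codimension zero submanifold, with the same fixed boundary part and of relative handle dimension $\le p$. We use induction on $p\le d-3$.

If $p=0$, then $L_n$ consists of a collar and $k_n$ discs. Evaluation at their centers gives a map
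\[ X(S)\lra\hocolim_n\,\Conf_{k_n}(\intr Y_n^S). \]
The target is a limit diagram by lemmas~\ref{lem-conf} and~\ref{lem-tame}. For each $n$, evaluation only forgets frames at the points, up to homotopy. So the squares induced by $\emptyset\subset S$ are homotopy cartesian, and they remain so in the colimit. The homotopy fiber diagrams are therefore equivalent to constant ones, and $X$ is a limit diagram.

If $p>0$, choose an infinite sequence of disjoint parallel thickened cocores in each $p$-handle of each $L^i$. Let $C_a$ be the union of the $a$-th members of these sequences. For a finite nonempty set $R$,
\[ X_R(S)=\hocolim_n\,\emb(L_n\smin C_R,Y_n^S) \]
is a limit diagram by induction. Sequential homotopy colimits commute with finite homotopy limits and preserve connectivity. So by the estimate for \eqref{eqn-GK}, the map $X(S)\to\holim_{\emptyset\ne R\subset[r]}X_R(S)$ is $(3-d+r)$-connected. Letting $r$ tend to infinity exhibits $X$ as a homotopy limit of limit diagrams.
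\end{proof}

\begin{proof}[Conclusion of proof of proposition~\ref{prop-fill}]
Build each $Q$ in definition~\ref{defn-star} from a collar on its distinguished disc, using handles of positive index in increasing order. Let $Q^{(2)}$ be the part up to index two. It is spin and has a $2$-dimensional spine, so it is parallelizable and immerses in $\RR^d$ by immersion theory. Since $d\ge5$, general position makes the immersion injective near the spine. So $Q^{(2)}$ embeds in $\RR^d$.

Let $V^{(2)}$ be the union of $V$ and all the $Q^{(2)}$. Absorbing them simultaneously shows that $\Phi(V)\to\Phi(V^{(2)})$ has a left inverse up to homotopy. Lemma~\ref{lem-handles}, applied once for each index $\ge3$, gives $\Phi(V^{(2)})\simeq\Phi(V^*)$. The same applies with $V^*$ in place of $V$. Hence the composition
\begin{equation}\label{eqn-twice}
\Phi(V)\lra\Phi(V^*)\lra\Phi(V^{**})
\end{equation}
has a left inverse in the weak homotopy category.

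By lemma~\ref{lem-spare} for $V$ and $V^*$, the space $\Phi_{m+1}(V^*)$ is nonempty and maps to a single component of $\Phi_m(V^{**})$. These components are compatible as $m$ varies. So $\Phi(V^{**})$ is nonempty, and therefore $\Phi(V)$ is nonempty. Choose a base point and use the Milnor sequences
\[ 1\to{\lim_m}^1\,\pi_{k+1}\Phi_m\lra\pi_k\Phi\lra\lim_m\pi_k\Phi_m\to1, \]
which are sequences of pointed sets if $k=0$. By lemma~\ref{lem-spare}, both maps of towers underlying \eqref{eqn-twice} are trivial on homotopy groups and sets after shifting $m$ by one. The first map therefore takes $\pi_k\Phi(V)$ into the $\lim^1$ term, and the second takes that term to the base point. So \eqref{eqn-twice} is both injective and trivial on every $\pi_k$. Hence $\Phi(V)$ is weakly contractible.
\end{proof}

\begin{rem}
Several ingredients have precedents. Lifting embeddings to covering spaces is used for surfaces in \cite{KK1}. Cancelling a handle in the presence of a dual sphere, as in case (iii), is the mechanism in \cite{KT} and \cite{B}. The passage from a manifold to a thickened $2$-skeleton follows the proof of tangential $2$-type invariance in \cite{KK2}.
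\end{rem}

\section{Recovering embeddings}\label{sec-solid}
\subsection{Solid points}
Assume $\partial N=Z$. An embedding \emph{represents} $\xi\in T(M,N)$ if it maps to the path component of $\xi$. Call $\xi$ \emph{solid} if the homotopy fiber of \eqref{eqn-emb} over $\xi$ is weakly contractible. A solid point has a representative, unique up to isotopy. If $M$ is thin, all points are solid.

\begin{lem}\label{lem-step}
Let $M=M'\cup H$ be compact and let $\xi\in T(M,N)$. Suppose that $\xi|M_S$ is solid for all $S\ne\emptyset$, and that proposition~\ref{prop-fill} applies to the exterior of every representative of $\xi|M'$. Then $\xi$ is solid.
\end{lem}

\begin{proof}
By lemma~\ref{lem-descent}, the map \eqref{eqn-emb} is equivalent to the composition
\[ \emb(M,N)\lra\holim_{S\ne\emptyset}\emb(M_S,N)\lra\holim_{S\ne\emptyset}T(M_S,N). \]
The second map has a weakly contractible homotopy fiber over $\xi$. Choose a point $\xi'$ in it. The first map is a map over $\emb(M',N)$, and $\xi'$ lies over a representative of $\xi|M'$, with exterior $V$ say. The map of fibers over that representative is $E_\emptyset(V)\to\Lambda E(V)$. It is a weak equivalence by assumption.
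\end{proof}

\begin{lem}\label{lem-local}
Let $M$ be compact, obtained from a thin $M_0$ by attaching disjoint $(d-1)$-handles, and let $\xi\in T(M,N)$. If a representative of $\xi|M_0$ has admissible exterior, then $\xi$ is solid.
\end{lem}

\begin{proof}
Use induction on the number of $(d-1)$-handles, and let $H$ be one of them. For $s\in S$, the manifold $M_0\cup H_{\{s\}}$ is $M_0$ with a collar added, and a representative of $\xi$ on it restricts to one on the thin manifold $M_0\cup H_S$. This restriction changes the exterior by attaching $1$-handles. So $\xi|M_S$ is solid, by lemma~\ref{lem-adm} and induction. Next, let $V$ be the exterior of a representative of $\xi|M'$. Restriction to $M_0$ attaches $1$-handles to $V$, so $V$ is admissible. Apply lemma~\ref{lem-step}.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-emb}, cases \emph{(a)}, \emph{(c)} and \emph{(d)}]
Both sides of \eqref{eqn-emb} take an exhaustion of $M$ by compact $Z$-submanifolds to a homotopy limit. So we can replace $M$ by a compact manifold with free boundary.

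In cases (a) and (c) all exteriors in $N$ are admissible. For (c), note that having a spin universal cover means that $w_2$ vanishes on spherical classes, and codimension zero submanifolds inherit this. If $M$ has no $d$-handles, lemma~\ref{lem-local} shows that all points are solid. In general use induction on the number of $d$-handles, with lemma~\ref{lem-step} and proposition~\ref{prop-fill}(i).

In case (d) we can exhaust by connected submanifolds with nonempty connected free boundary. To get these, add the compact complementary components and then join the free boundary components by $1$-handles in the one remaining complementary component. Such a manifold can be built without $d$-handles. Puncturing a $(d-1)$-handle preserves orientability and connectedness of the free boundary. Use induction on the number of $(d-1)$-handles, with lemma~\ref{lem-step} and proposition~\ref{prop-fill}(iii).
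\end{proof}

\subsection{The compact case}
Let $M$ be compact and connected with $\partial M=Z$. Let $H$ be a disc in its interior, viewed as a $d$-handle. By lemma~\ref{lem-step} and proposition~\ref{prop-fill}(i), a point $\xi\in T(M,N)$ is solid if $\xi|M_S$ is solid for all $S\ne\emptyset$. Each of these $M_S$ can be built without $d$-handles. Fix $S$ and let $M_0$ be the thin part of $M_S$ in such a decomposition. By lemma~\ref{lem-local}, we only need to see that a representative of $\xi|M_0$ has admissible exterior.

\begin{proof}[Proof of theorem~\ref{thm-emb}, case \emph{(b)}]
The closure $\Gamma$ of $M\smin M_0$ is a union of balls and $1$-handles. It is connected, since $M$ is obtained from it by attaching handles of index $\ge2$. By general position there is an ambient isotopy taking $\Gamma$ to a submanifold $\Gamma'$ disjoint from $\Gamma$. Let $\Gamma^-$ be $\Gamma$ with a collar removed, and let $b$ be a small closed ball in the interior of that collar, with center $x$.

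The manifolds $M\smin\intr\Gamma^-$ and $M\smin\intr\Gamma'$ are thin. Let $e$ and $e'$ represent the restrictions of $\xi$ to them. Put $P=M\smin\intr(\Gamma\cup\Gamma')$. Both $e$ and $e'$ restrict to representatives of $\xi|(P\sqcup b)$. With $G$ as in \eqref{eqn-G}, evaluation at $x$ gives a map $T(P\sqcup b,N)\to TG(P)$. It follows that $(e|P,e(x))$ and $(e'|P,e'(x))$ map to the same component of $TG(P)$.

By theorem~\ref{thm-comp}, the homotopy fibers of $TG(P)\to T(P,N)$ through these two points are $N\smin e(P)$ and $N\smin e'(P)$. We obtain a based weak equivalence
\[ \big(N\smin e(P),\,e(x)\big)\simeq\big(N\smin e'(P),\,e'(x)\big). \]
The base component on the right is $e'(\intr\Gamma)$. The base component on the left is the interior of the only component of the exterior of $e|M_0$ which has nonempty boundary. That component therefore has the homotopy type of a graph. Its universal cover is contractible, hence spin. So the exterior is admissible.
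\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-four}]
If $\xi$ is represented by an embedding of $M$, then the exterior of its restriction to $M_0$ is a union of balls and $1$-handles. This is admissible, so $\xi$ is solid. That proves the first statement. Moreover an embedding $M\to N$ is a diffeomorphism and induces an equivalence $h_M\to h_N$.

Conversely let $M,N$ be orientable and let $\xi$ be an equivalence, with inverse $\eta$. Choose $s\in S$. By theorem~\ref{thm-emb}(d), the restriction of $\xi$ to $M_{\{s\}}$ has a representative $e$. Its exterior $C$ is compact and connected, with boundary $S^3$. Let $N_1$ be $N$ with an open ball in $\intr C$ removed. For the same reason $\eta|N_1$ has a representative $f\colon N_1\to M$. Then $fe$ and the inclusion represent the same point of $T(M_{\{s\}},M)$, so they are isotopic. The exterior of $fe$ is therefore a ball, and it contains $f(C\cap N_1)$.

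Now $C\cap N_1$ is a closed connected manifold with two open balls removed, and $C$ is the same manifold with one removed. By the disc theorem $C$ embeds in $C\cap N_1$, hence in $\RR^4$. By van Kampen's theorem in $S^4$ it is simply connected, and so it is admissible. The exterior of $e|M_0$ is obtained from $C$ and some balls by attaching $1$-handles, so it is admissible too. Hence $\xi$ is solid, and is represented by a diffeomorphism.
\end{proof}

\subsection{Discs and string links}
For a disc, very special thin submanifolds are enough. Let $P\subset D^2$ be a compact subsurface containing a collar on $\partial D^2$. Let $F(P)$ be the space of embeddings $P\times D^{d-2}\to D^2\times D^{d-2}$ which agree with the inclusion on the part lying in the boundary of $D^2\times D^{d-2}$. If $P$ consists of a collar and $k$ discs, this is the space of framed codimension two string links with $k$ strands.

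\begin{cor}
For $d\ge3$ and $d\ne4$, restriction is a weak equivalence
\[ \Diff_\partial(D^d)\lra\holim_{P\in\sK(D^2)}F(P). \]
\end{cor}

The right-hand side is the limit of an ordinary Taylor tower, in manifold calculus on $D^2$ relative to the boundary.

\begin{proof}
We apply corollary~\ref{cor-induction} in dimension two. Let $G(P)$ consist of the pairs $(i,f)$ where $i\in\emb(P,D^2)$ and $f$ is an embedding of $P\times D^{d-2}$ with boundary condition $i\times\mathrm{id}$. The fiber over the inclusion is $F(P)$.

Let $D$ be $D^2\times D^{d-2}$ with an outer collar added, and let $\bar P$ be the union of $P\times D^{d-2}$ and that collar. Then $F(P)\simeq\emb(\bar P,D)$, naturally in $P$. A $j$-handle of $P$ gives a $(j+d-2)$-handle of $\bar P$. Puncturing the former at discs $B_s$ is the same, up to a natural isotopy equivalence, as puncturing the latter at the discs $B_s\times\frac12D^{d-2}$. All exteriors in $D$ are admissible. So $S\mapsto F(P_S)$ is a limit diagram by proposition~\ref{prop-fill}.
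\end{proof}

\begin{rem}
We have not decided whether \eqref{eqn-emb} is a weak equivalence in the cases which theorems~\ref{thm-emb} and~\ref{thm-four} omit. The spin condition in (c) is used only to absorb the manifolds $Q^{(2)}$. In dimension four that step is not available even for spin manifolds, since their $2$-handlebodies can have nonzero intersection forms.
\end{rem}

\end{document}
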